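# Oscillatory motions in the planar N-body problem for every N ≥ 4 and all masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N\ge4$ and every choice of positive masses, the planar Newtonian $N$-body problem has collision-free oscillatory solutions. One body can be made to perform any prescribed sequence of large excursions while the others stay bounded. In particular, bounded, oscillatory, parabolic and hyperbolic behaviour can be combined freely in the past and the future.

## 1. Introduction

A solution of the $N$-body problem is *oscillatory* if the diameter of the configuration has infinite upper limit and finite lower limit as $t\to\infty$. Chazy listed this possibility for three bodies in 1922, without knowing whether it occurs.

**Previous results.** For three bodies, examples with special masses are due to Sitnikov, Alekseev and Llibre–Simó; see [Mos, GMPS] for the history. Moeckel [Mo2] treated a large set of masses in the plane. The best result is that of Guardia, Martín, Paradela and Seara [GMPS], refined in [GP]. They obtain oscillatory motions, and the sixteen combinations of past and future behaviour mentioned above, for any three masses that are not all equal.

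Much less was known for $N\ge4$. Saari and Xia [SX] obtained oscillatory motions for each $N$ and *some* masses, starting from the collinear three-body problem, where binary collisions are regularized. Seara and Zhang [SZ] treated a restricted four-body problem. I know of no earlier result for arbitrary masses for any $N\ge 4$.

**Notation.** Identify the plane with $\mathbb C$. Let $Q_j$ be the position of body $j$ relative to the centre of mass of bodies $1,\dots,j-1$. Put $v_j=\dot Q_j$, $M_j=m_1+\dots+m_j$ and $\mu_j=m_jM_{j-1}/M_j$.

**Theorem 1.** *Let $N\ge4$ and $m_1,\dots,m_N>0$. There are positive constants $r_0,d_0,v_0$ and a compact collision-free set $K$ of states of the first $N-1$ bodies with the following property.*

*Let $J\subset\mathbb Z$ be a nonempty interval, finite or infinite, and let $d_j\ge d_0$ $(j\in J)$ be real numbers. If $J$ is bounded above, choose $v_+\in[0,v_0]$. If $J$ is bounded below, choose $v_-\in[0,v_0]$. Then there is a collision-free solution of negative energy, defined for all $t\in\mathbb R$, such that:*

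1. *The state of the first $N-1$ bodies always lies in $K$.*
2. *The bounded components of $\{t:|Q_N(t)|>r_0\}$ are indexed in order by $J$, and the maximum of $|Q_N|$ on the $j$-th one is within $1$ of $d_j$.*
3. *If $J$ is bounded above, then $|Q_N|\to\infty$ and $|v_N|\to v_+$ as $t\to+\infty$. If $J$ is bounded below, the same holds with $v_-$ as $t\to-\infty$.*

**Corollary 2.** *For every $N\ge4$, all masses and every negative energy, each of the sixteen past–future combinations of bounded motion, oscillatory motion, parabolic escape of one body and hyperbolic escape of one body occurs. Moreover, the flow has a compact collision-free invariant set of positive topological entropy.*

**Method.** The starting point is the idea of Delshams, Kaloshin, de la Rosa and Seara [DKRS]: when several homoclinic excursions change the slow variables in independent directions, one can steer those variables by switching between the excursions. In [DKRS] the excursions are made by the comet being steered. Here they are made by an inner triple, whose quadrupole moment then steers a fourth body. The fourth body's quadrupole moment steers a fifth, and so on.

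The use of a horseshoe to drive slow variables goes back to [GT, BG], and the feedback in Section 3 is of Jurdjevic–Quinn type [JQ].

Apart from standard hyperbolic theory, the proof uses one external result, Theorem A in Section 6. It is not needed when $m_1=m_2=m_3$.

## 2. Steerable clusters

Let $b_n=(h_n,c_n)$ be the energy and angular momentum of the first $n$ bodies about their centre of mass. Their moment of inertia and quadrupole moment are
$$I_n=\sum_{j=2}^n\mu_j|Q_j|^2,\qquad q_n=\sum_{j=2}^n\mu_jQ_j^2\in\mathbb C .$$
Let $y_n=(Q_j,v_j)_{j>n}$ denote the outer variables. Given $b^*,\nu,\rho$, call a state *safe* if:

- $|b_n-b^*|\le\nu$;
- $|v_j|\le1$ for $j>n$;
- the bodies $j>n$ are at distance at least $\rho$ from each other and from the centre of mass of the first $n$.

Divide time into *rounds* $[kT,(k+1)T]$. An *observation* $\hat y_k$ is a path in the space of outer variables, defined on $[0,kT]$. A *strategy* is any rule, not necessarily continuous, that assigns to $\hat y_0,\dots,\hat y_k$ a *command* $\lambda_k\in\mathbb C$ with $|\lambda_k|=1$.

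**Definition.** The first $n$ bodies $(3\le n<N)$ are *steerable* if there are $b^*=(h^*,c^*)$, positive constants $\nu_0<\nu<-h^*/2$ and $\rho,T,I_0,C,\kappa$, and a compact collision-free set $K$ of $n$-body states of diameter less than $\rho/2$, with the following property.

For every safe initial value of $y_n$ and every strategy, there are an $N$-body solution with this initial value and $|b_n(0)-b^*|\le\nu_0$, and observations $\hat y_k$, such that the following hold as long as the solution has remained safe.

- **(S1)** The state of the first $n$ bodies lies in $K$.
- **(S2)** $|\hat y_k(t)-y_n(t)|\le Ce^{-\kappa(kT-t)}$ for $0\le t\le kT$.
- **(S3)** On the $k$-th round, $\ \operatorname{Re}\big(\bar\lambda_k\int q_n\,dt\big)\ge1+\big|\int(I_n-I_0)\,dt\big|$.

So the mean quadrupole can be pointed in any direction, on the basis of slightly inaccurate knowledge of the past.

### Engines

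Fix three masses and a level $b^*$ of negative energy. Modulo rotations the level is five-dimensional. Let $\Sigma\subset\mathbb R^4$ be a local cross-section, and let $\varphi$ be an angle on the rotation circles over $\Sigma$.

Let $f$ be a smooth map from an open subset of $\Sigma$ to $\Sigma$, obtained by following collision-free solutions for a positive time. We allow two equal masses to be relabelled on the way. Call the arc from $(x,\varphi)$ to $(f(x),\varphi+g(x))$ a *block*. For the block starting at $(x,0)$ put
$$\mathbf q(x)=\int q_3\,dt,\qquad \mathbf i(x)=\int(I_3-I_0)\,dt .$$

An *engine* consists of such an $f$, a constant $I_0>0$, a finite alphabet $\mathcal A$, and orbits $(x_i^\omega)_{i\in\mathbb Z}$ of $f$. These orbits depend continuously and shift-equivariantly on $\omega\in\mathcal A^{\mathbb Z}$, and satisfy:

- **(E1)** (Hyperbolicity.) The operators $(\mathcal L^\omega w)_i=w_{i+1}-Df(x_i^\omega)w_i$ have uniformly bounded inverses on $\ell^\infty$.
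- **(E2)** If $\omega_i=\omega'_i$ for $i<0$, then $\sum_{i<0}|g(x_i^\omega)-g(x_i^{\omega'})|\le1/100$.
- **(E3)** $\mathbf q(x_0^\omega)\neq0$ for all $\omega$. For every unit $\lambda\in\mathbb C$ there is $a\in\mathcal A$ such that $\operatorname{Re}(\bar\lambda\mathbf q)\ge|\mathbf i|+|\mathbf q|/3$ at $x_0^\omega$ whenever $\omega_0=a$.

**Proposition 3.** *Any three positive masses admit an engine.*

This is proved in Sections 5 and 6.

**Proposition 4.** *The first three bodies are steerable.*

*Proof.* Take an engine.

*Step 1: the return map.* Cut off the forces involving a body $j\ge4$ at distances below $\rho$. Replace $\dot Q_j=v_j$ $(j\ge4)$ by $\dot Q_j=\chi(v_j)$, where $\chi$ is smooth, compactly supported and the identity on the unit disc. Nothing changes at safe states.

Near the engine, the new system is $\varepsilon$-close in $C^1$ to the product of the three-body flow with $\dot Q_j=\chi(v_j)$, $\dot v_j=0$. This is uniform in $y_3$, and $\varepsilon\to0$ as $\rho\to\infty$.

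Extend $\Sigma$ to nearby levels $b$. Write $y_3=(Q,v)$ and $\zeta=(\varphi,t,Q)$. The return map has the form
$$x'=f(x,b)+O(\varepsilon),\qquad (b',v')=(b,v)+O(\varepsilon),\qquad \zeta'=\zeta+Z(x,b,v)+O(\varepsilon).$$
In the arguments of $f$, $Z$ and the error terms, replace $b$ by its nearest point in $\{|b-b^*|\le\nu\}$. Again nothing changes at safe states. Now $Z$ is bounded and Lipschitz, and the error terms have size and Lipschitz constant $O(\varepsilon)$.

*Step 2: an orbit for each $\omega$.* Fix $b_0=b^*$, $\varphi_0=t_0=0$ and the given initial value of $y_3$. For $i<0$ impose the unperturbed equation $x_{i+1}=f(x_i,b^*)$.

Use the norm $\|w\|=\sup_i\theta^{\max(i,0)}|w_i|$. Choose $\theta<1$ so close to $1$ that the inverses in (E1) are uniformly bounded in this norm too.

A sequence $(x_i)$ determines $(b_i,v_i,\zeta_i)_{i\ge0}$ recursively. The summation operator $w\mapsto(\sum_{0\le j<i}w_j)_i$ has norm at most $1/(1-\theta)$. Hence, for small $\varepsilon$, the differences between two such sequences satisfy
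$$\|\Delta(b,v)\|\le C\varepsilon\|\Delta x\|,\qquad \|\Delta\zeta\|\le C\|\Delta x\|.\tag{1}$$

Put $x=x^\omega+w$. The equation for $x$ reads $\mathcal L^\omega w=\mathcal N(w)$. On the complete set $\{\sup|w_i|\le\eta\}$ we have $\sup|\mathcal N_i|\le C(\eta^2+\nu+\varepsilon)$. By (1), $\mathcal N$ has Lipschitz constant $C(\eta+\nu+\varepsilon)$ for $\|\cdot\|$. Fix $\eta$ small, and then take $\nu,\varepsilon$ small. The contraction principle gives an orbit $X(\omega)$, and it satisfies
$$\sup_i|x_i-x_i^\omega|\le C(\nu+\varepsilon).\tag{2}$$

Suppose that $\omega$ and $\omega'$ agree for $i<k$, where $k\ge0$. By uniform continuity there is $m=m(\eta)$ with $|x_i^\omega-x_i^{\omega'}|\le\eta$ for $i<k-m$. For these $i$, the difference of the two orbits obeys
$$|(\mathcal L^\omega\Delta x)_i|\le C(\eta+\nu+\varepsilon)|\Delta x_i|+C|\Delta(b,v)_i|+C\varepsilon|\Delta\zeta_i| .$$
For the other $i$ the left side is bounded. With (1) this gives $\|\Delta x\|\le\frac12\|\Delta x\|+C\theta^k$. Therefore
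$$|\Delta(x,b,v,\zeta)_i|\le C\theta^{k-i}\qquad(0\le i\le k),\tag{3}$$
with $C$ independent of $\nu$ and $\varepsilon$.

Use (3) at the index $\max(k-l,0)$, and (2) and (E2) for the remaining steps. We get
$$|\Delta\varphi_k|\le C\theta^l+\tfrac1{100}+Cl(\nu+\varepsilon)\le\tfrac1{50},\tag{4}$$
after choosing $l$ large and then $\nu,\varepsilon$ small.

*Step 3: choosing $\omega$.* Fix a default symbol and use it for $i<0$. Suppose $\omega_0,\dots,\omega_{k-1}$ have been chosen. Let $X^k$ be the orbit obtained by continuing with default symbols. Let $\hat t_k,\hat\varphi_k$ be its time and angle at the $k$-th return.

When $\hat t_k\ge jT$ for the first time, let $\hat y_j$ be the outer path of $X^k$ on $[0,jT]$, and obtain $\lambda_j$ from the strategy. At every stage, choose $\omega_k$ by applying (E3) to $\lambda e^{-2i\hat\varphi_k}$, where $\lambda$ is the latest command.

Consider $X(\omega)$ for the resulting sequence. While it is safe, it is a true solution. Estimate (2) gives (S1). Estimate (3) gives (S2), since block durations are bounded above and below.

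By (3), every block inside $[jT+C,(j+1)T-C]$ was chosen using $\lambda_j$. By (E3), (2) and (4), each such block satisfies
$$\operatorname{Re}\Big(\bar\lambda_j\int q_3\,dt\Big)-\Big|\int(I_3-I_0)\,dt\Big|\ge\tfrac14\min_\omega|\mathbf q(x_0^\omega)|>0 .$$
The rest of the round contributes an amount bounded independently of $T$. So (S3) holds for large $T$. ∎

## 3. Adding one body

Assume the first $n$ bodies are steerable. Write
$$Q=Q_{n+1}=re^{i\alpha},\qquad v=\dot Q,\qquad M=M_{n+1},\qquad G=\operatorname{Im}(\bar Qv).$$
Suppose that the state is safe, that $r$ is large, and that any bodies beyond the $(n+1)$-st contribute at most $r^{-5}$ to $\ddot Q$. The multipole expansion gives
$$\ddot Q=\nabla\Big(\frac Mr+\frac M{M_n}W\Big)+O(r^{-5}),\qquad W=\frac{I_n+3\operatorname{Re}(q_ne^{-2i\alpha})}{4r^3}.$$
With $\Lambda=MI_0/(4M_n)$, write this as
$$\ddot Q=\nabla\Big(\frac Mr+\frac\Lambda{r^3}\Big)+F,\qquad|F|\le Cr^{-4}.\tag{5}$$

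**What a strategy knows.** By (S2) it knows $Q(kT)$ up to $O(1)$. It can also read $\hat y_k$ with a delay of order $\log^2r$, or use the initial data if less time has elapsed. That reading has an error smaller than any power of $1/r$. Hence it knows $v(kT)$ up to $O(r^{-2}\log^2r)$. Likewise, it knows each first integral $\Phi$ of the central force used below up to $O(\log^2 r)$ times the bound for $|\dot\Phi|$ given by (5).

**Pushing.** Let $e$ be a unit vector with polar components $e_r,e_\alpha$. Then
$$e\cdot\nabla W=r^{-4}\big(l_0I_n+\operatorname{Re}(\bar l_1q_n)\big),\qquad l_0=-\tfrac34e_r,\quad l_1=e^{2i\alpha}\big(-\tfrac94e_r+\tfrac32ie_\alpha\big).$$
Note that $|l_1|\ge\frac32\ge|l_0|$. Command $\lambda_k=l_1/|l_1|$, computed at the observed position. Since $Q$ moves by $O(1)$ during a round, (S3) gives
$$e\cdot\int_{kT}^{(k+1)T}F\,dt\ \ge\ \tfrac32r^{-4}-O(r^{-5})\ \ge\ r^{-4}.\tag{6}$$
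We call this *pushing along $e$*.

For large $R$, call $(Q/R,\sqrt R\,v)$ the *scaled state*, and put $s=R^{-7/2}$. Over $O(R^{3/2})$ rounds, the scaled motion follows a Kepler orbit up to $o(1)$. Here and in Section 4, $o(\cdot)$ refers to $R\to\infty$.

**Lemma 5.** *Let $\Phi$ be a vector of first integrals of the central force. Assume it is bounded in $C^2$, uniformly in $R$, near a compact set of scaled states with $Q\ne0$. Let $B$ be its derivative with respect to the scaled velocity. Let $\Phi_k^*$ be targets known to the strategy, with $|\Phi^*_{k+1}-\Phi^*_k|\le R^{-4}$. Write $\Phi(kT)-\Phi_k^*=D_ke_k$ with $D_k\ge0$ and $|e_k|=1$.*

*There is a strategy such that, while the scaled state is in the compact set, $\Phi$ changes by $O(s)$ per round, and*
$$D_{k+1}\le D_k-s\,(R/r)^4\,|B^{\mathsf T}e_k|+o(s)\qquad\text{whenever }D_k\ge R^{-3}.\tag{7}$$

*Proof.* We have $\dot\Phi=\sqrt R\,BF=O(s)$. So the strategy knows $\Phi(kT)$ up to $O(s\log^2R)=o(R^{-3})$. If $D_k\ge R^{-3}$, it therefore knows $B^{\mathsf T}e_k$ up to $o(1)$. Push opposite to the estimated vector, or arbitrarily if that vector vanishes. Then (7) follows from (6) and the inequality $|De+\Delta|\le D+e\cdot\Delta+|\Delta|^2/(2D)$. ∎

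**Proposition 6.** *If the first $n$ bodies are steerable and $n+1<N$, so are the first $n+1$.*

*Proof.* We keep body $n+1$ on an ellipse of size about $R$ and small eccentricity $\epsilon$, and turn its axis on command.

Put $M'=M+3\Lambda/R^2$. Where $r/R=1+O(\epsilon)$, the central force in (5) differs from $\nabla(M'/r)$ by $O(\epsilon r^{-4})$. Fix $\epsilon>0$ small, independently of $R$, and absorb this difference into $F$. The final bound in (6) survives. So Lemma 5 applies to the Kepler integrals
$$\Phi=\big(A,\ G/\sqrt{M'R}\big),\qquad A=-iGv/M'-e^{i\alpha},$$
where $A$ is the eccentricity vector. Use targets $(A_k^*,1)$ with $|A^*_k|=\epsilon$, and start with $D_0=0$.

On the circular orbit, a velocity increment with polar components $(\delta_r,\delta_\alpha)$ changes $\Phi$, to first order, by a constant multiple of
$$\big(e^{i\alpha}(2\delta_\alpha-i\delta_r),\ \delta_\alpha\big).$$
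As $\alpha$ varies, these vectors span $\mathbb C\times\mathbb R$. So the mean of $|B^{\mathsf T}e|$ over a revolution is bounded below, uniformly in the unit vector $e$. By continuity this remains true for small $\epsilon$.

A revolution takes $O(R^{3/2})$ rounds and changes $\Phi-\Phi^*$ by $O(R^{-2})$. If $D_k\ge1/R$ at its start, then $e_k$ changes by only $o(1)$ during it, and (7) shows that $D$ decreases over the revolution. Consequently $D\le2/R$ throughout. In particular,
$$b_{n+1}=b_n+\big(0,\mu_{n+1}\sqrt{M'R}\big)+O(R^{-1/2}).\tag{8}$$

Define the new $b^*$ by adding $(0,\mu_{n+1}\sqrt{M'R})$ to the old one. Choose new tolerances with $\nu_0<\nu_0'<\nu'<\nu$. Take $R$ large, and then the new separation $\rho'$ very large. By (8), the initial condition on $b_{n+1}$ holds. Also, while the state is safe at level $n+1$, it cannot cease to be safe at level $n$, and the assumptions made at the start of this section hold. This gives (S1).

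Take new rounds of length $T\lceil R^5\rceil$ and pass on the corresponding observations. Then (S2) is inherited.

On receiving a command $\lambda$, move $A^*$ along its circle to $\epsilon\sqrt\lambda$ and keep it there. The move takes $O(R^4)$ old rounds, a vanishing fraction of the new round. On a Kepler ellipse with semi-major axis $a$, the time averages of $|Q|^2$ and $Q^2$ are $a^2(1+\frac32|A|^2)$ and $\frac52a^2A^2$.

Put $a=R/(1-\epsilon^2)$, and take $\mu_{n+1}a^2(1+\frac32\epsilon^2)$ as the new $I_0$. Over a new round, the mean of $I_{n+1}-I_0$ is $o(R^2)$, and the mean of $q_{n+1}$ is $\frac52\mu_{n+1}a^2\epsilon^2\lambda+o(R^2)$. This gives (S3). ∎

## 4. Proof of Theorem 1

By Propositions 4 and 6, the first $N-1$ bodies are steerable. Use the notation of Section 3 with $n=N-1$, and put
$$E=\frac{|v|^2}2-\frac Mr-\frac\Lambda{r^3},\qquad\Phi=\Big(RE,\ \frac G{\sqrt R}\Big),\qquad V(r)=\frac{MR}{2r^2}-\frac Mr-\frac\Lambda{r^3}.$$
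We fix a large $L$ first, and then a large $R$. Set $r_0=3LR$, $d_0=R^4$ and $v_0=R^{-2}$.

The target for $G$ is always $\sqrt{MR}$. The energy target $E^*$ is $V(d_j)$ for the $j$-th excursion, and $v_\pm^2/2$ for an unbounded arc. In all cases $E^*=O(R^{-4})$.

The strategy has two modes. It enters the *inner mode* when the observed $r$ falls to $LR$, and at that moment it passes to the next energy target. It enters the *outer mode* when the observed $r$ reaches $2LR$.

**Inner mode.** Use Lemma 5. Suppose $D=O(R^{-2})$ at entry. Then the scaled orbit is $o(1)$-close to a rotated copy of the parabola $r/R=1/(1+\cos\alpha)$, and the mode lasts $O(R^{3/2})$ rounds.

The determinant of $B$ is, up to sign, the scaled product $Q\cdot v$. It is bounded away from zero on the outgoing arc $R\le r\le2R$. So the terms $s(R/r)^4|B^{\mathsf T}e_k|$ in (7) add up to at least $2\gamma R^{-2}$, with $\gamma>0$ independent of $L$ and $R$. The terms $o(s)$ add up to $o(R^{-2})$.

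If $D\le\gamma R^{-2}$ at entry, then $D$ must therefore drop below $R^{-3}$ at some time. After the last such time it grows by at most $o(R^{-2})$. We have proved:
$$D\le\gamma R^{-2}\text{ at entry}\quad\Longrightarrow\quad D=o(R^{-2})\text{ at exit}.\tag{9}$$

**Outer mode.** By (9), we start with $|E-E^*|=o(R^{-3})$ and $|G-\sqrt{MR}|=o(R^{-3/2})$. Push along the estimated direction of $-v$ if the estimated energy exceeds $E^*$, and along that of $v$ otherwise. We argue for as long as $MR/2\le G^2\le2MR$; estimate (11) will show that this never fails.

Put $p=|v|r^{-4}$. Since $|v|\ge G/r$, both the error in the estimate of $v$ and the change of $v$ during the observation delay or during a round are $o(|v|)$. Also $\dot E=v\cdot F=O(p)$, so $E$ is known up to $O(p\log^2r)=o(r^{-7/2})$. There are two cases in each round.

- If $|E-E^*|\ge r^{-7/2}$, the estimated sign is correct. By (6), $|E-E^*|$ decreases by at least $p/2$.
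- Otherwise, $|E-E^*|\le2r^{-7/2}$ at the end of the round.

During a round, $r^{-3}$ changes by at most $4Tp$. So the inequality $|E-E^*|\le r^{-3}/(8T)$, which holds initially, passes from each round to the next. At all times in this mode,
$$|E-E^*|\le r^{-3}/(4T).\tag{10}$$

Next, for large $L$,
$$\ddot r=G^2r^{-3}-Mr^{-2}+O(r^{-4})\le-M/(2r^2).$$
So $r$ is concave. On a monotone arc with largest radius $r_1$, we have $\dot r^2\ge M(1/r-1/r_1)$. It follows that $\int r^{-3}dt\le C(LR)^{-3/2}$ over the whole mode, however long it lasts. Since $|\dot G|\le Cr^{-3}$,
$$|G-\sqrt{MR}|\le C(LR)^{-3/2},\tag{11}$$
with $C$ independent of $L$.

At a turning point $r_1$, (10) and (11) give
$$|V(r_1)-E^*|=O(R^{-1}r_1^{-2}).\tag{12}$$

If $E^*\ge0$, then (12) is impossible. So an outgoing orbit never turns, and $r\to\infty$ by the bound on $\ddot r$. By (10), $|v|\to\sqrt{2E^*}$.

If $E^*=V(d_j)<0$, then (10) rules out $r\to\infty$. So the orbit turns and comes back. In this range $|V(r_1)-V(d_j)|\ge\frac M2|1/r_1-1/d_j|$, so (12) gives $|r_1-d_j|=O(1/R)$.

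On re-entering the inner mode, with the target updated, (10) and (11) give
$$D\le\big(CL^{-3/2}+o(1)\big)R^{-2}.$$
This is at most $\gamma R^{-2}$ if $L$ is large. So (9) applies again, and the construction continues indefinitely.

**Safety.** The total energy and angular momentum are conserved. The last body contributes $O(1/R)$ to the energy, and $G$ varies by $O(R^{-3/2})$. So $b_{N-1}$ stays within $\nu_0+O(1/R)<\nu$ of $b^*$. Also $r\ge R/3$ and $|v|=O(R^{-1/2})$. Thus the solution is safe forever, and its total energy is negative.

**The past.** We may start in the outer mode at any radius $r\ge2LR$, with $\dot r<0$, $G=\sqrt{MR}$ and $E=E^*\in[0,v_0^2/2]$.

If $J$ is bounded below, start with $E^*=v_-^2/2$ and let the starting radius tend to infinity. Otherwise, realize the sequence $(d_j)_{j\ge-m}$ and let $m\to\infty$. In either case, place $t=0$ at the beginning of one fixed excursion.

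The states at $t=0$ lie in a compact collision-free set, so a subsequence converges. The speed is bounded, so the starting times tend to $-\infty$. The duration of each excursion is bounded in terms of its $d_j$, and the gaps between excursions are uniformly bounded. Hence the limit solution has properties 1 and 2. The bounds on $\ddot r$ and (10) pass to the limit and give property 3. ∎

*Proof of Corollary 2.* At each end of $J$, choose $d_j$ constant, or $d_j\to\infty$, or a finite end with $v_\pm=0$, or a finite end with $v_\pm>0$. Scaling gives any negative energy.

For the entropy, take $J=\mathbb Z$ and $d_j\in\{d_0,d_0+3\}$. These solutions lie in a compact collision-free invariant set. For every $k$ they provide $2^k$ uniformly separated orbit segments of duration at most $Ck$. ∎

It remains to prove Proposition 3. After relabelling, either $m_1=m_2=m_3$ or $m_1\ne m_2$. Apart from the terms in the definition of an engine, notation in the next two sections is local to each.

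## 5. An engine for three equal masses

We use Moeckel's orbits near triple collision [Mo1]; see also [MM]. Those papers use topological transversality. We need true transversality, and prove it here.

Normalize $m_k=1$ and $h=-1$. With $\zeta=e^{2\pi i/3}$, write the positions as $z_k=(\xi\zeta^k+\eta\zeta^{-k})/\sqrt3$. The kinetic energy is $\frac12(|\dot\xi|^2+|\dot\eta|^2)$, and
$$I=|\xi|^2+|\eta|^2,\qquad q=2\xi\eta,\qquad U=\sum_{k=0}^2|\xi-\zeta^k\eta|^{-1},$$
where $U$ is the force function.

The Lagrange solutions of angular momentum $c$ are $\gamma_c^+\subset\{\eta=0\}$ and $\gamma_c^-\subset\{\xi=0\}$. Exchanging two bodies exchanges $\xi$ and $\eta$. The symmetry $\eta\mapsto\zeta\eta$ fixes $\gamma^+_c$, preserves $I$, and multiplies $q$ by $\zeta$.

### Step 1. The Lagrange orbits are uniformly hyperbolic as $c\to0$

Put
$$\rho=|\xi|,\qquad \beta=\eta/\xi,\qquad Y=\rho^{3/2}\dot\eta/\xi,\qquad v+iw=\rho^{3/2}\dot\xi/\xi,$$
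and let $'=\rho^{3/2}d/dt$. Since $\rho U=3+\frac34|\beta|^2+O(|\beta|^3)$,
$$\beta'=Y-(v+iw)\beta,\qquad Y'=(\tfrac12v-iw)Y+\tfrac32\beta+O(|\beta|^2).$$
The two integrals read
$$w=c\rho^{-1/2}-\operatorname{Im}(\bar\beta Y),\qquad \tfrac12(v^2+w^2+|Y|^2)+\rho=\rho U .$$

Put $X=(\beta,Y)$ and $x=\log\rho$. At $X=0$, the point $(x,v)$ moves on the convex curve
$$\tfrac12v^2+\tfrac12c^2e^{-x}+e^x=3$$
with velocity $(v,\frac12c^2e^{-x}-e^x)$. Uniformly for small $c\ge0$, this velocity is bounded away from zero, and the defining function has bounded derivatives near the curve. So the curve has a tubular neighbourhood of uniform width.

Let $\sigma$ be the arclength coordinate in this neighbourhood, with $\sigma=0$ at the maximum of $\rho$. Near $X=0$ the reduced flow becomes
$$dX/d\sigma=\mathsf A_c(\sigma)X+O(|X|^2),\qquad\sigma\in\mathbb R,$$
with uniform $C^2$ bounds. For the linear part,
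$$\big(\operatorname{Re}\bar\beta Y\big)'=|Y|^2+\tfrac32|\beta|^2-\tfrac12v\operatorname{Re}\bar\beta Y .$$
This is uniformly positive definite, because $v^2\le6$. By the quadratic-form criterion [Co], there is a uniform exponential dichotomy with two stable and two unstable directions.

Hence the local stable and unstable manifolds have uniform size, and $X$ decays on them at a uniform exponential rate in $\sigma$. As $c\to0$, the equations converge in $C^1$ on bounded $\sigma$-intervals. By the Lyapunov–Perron construction, the slices of these manifolds at any fixed $\sigma$ converge in $C^1$.

For $c>0$, the orbits $\gamma_c^\pm$ are thus hyperbolic periodic orbits. For $c=0$, the manifolds $W^u(\gamma_0^\pm)$ and $W^s(\gamma_0^\pm)$ consist of the orbits that begin, respectively end, in an equilateral triple collision. All these manifolds are three-dimensional.

### Step 2. A transverse connection in the isosceles problem

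Let $c=0$, and consider the invariant plane $\xi=r\cos\psi$, $\eta=-r\sin\psi$. With $s=\sin2\psi$,
$$rU=\mathcal U(\psi)=(1+s)^{-1/2}+2(1-s/2)^{-1/2}.$$
On $[0,\pi/2]$ there are no binary collisions. The critical points in this interval are the equilateral minima $0$ and $\pi/2$, where $\mathcal U=3$, and the Euler maximum $\pi/4$, where $\mathcal U=5/\sqrt2$ and $\mathcal U''=-7/\sqrt2$.

In this step $v,w$ are McGehee's variables and $'=r^{3/2}d/dt$:
$$r'=rv,\quad\psi'=w,\quad v'=\tfrac12v^2+w^2-\mathcal U,\quad w'=\frac{d\mathcal U}{d\psi}-\tfrac12vw,\qquad\tfrac12(v^2+w^2)=\mathcal U-r .$$

On $r=0$ we have $v'=w^2/2$. Consider the unstable branch that leaves the saddle $(\psi,v)=(0,\sqrt6)$ towards $\psi>0$. Along it $v>\sqrt6$, hence $\mathcal U>3$, so it stays in $0<\psi<\pi/2$. By LaSalle's principle it converges to the Euler rest point with $v>0$.

The eigenvalues there are $v$ and $v(-\frac14\pm i\varkappa)$, with $\varkappa^2=51/80$. The local stable manifold lies in $\{r=0\}$, and the unstable manifold is Euler's homothetic orbit. No real part is the sum of a positive and a negative one, so the rest point is $C^1$-linearizable [Be].

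The isosceles part of $W^u(\gamma_0^+)$ is a surface. It is transverse to $\{r=0\}$ along the branch above, because this holds at the saddle and $\delta r'=v\,\delta r$ on $r=0$. In linearizing coordinates $(x,Z)\in\mathbb R\times\mathbb C$, it therefore contains a $C^1$ curve $Z=Z(x)$, $x>0$, extending to $x=0$ with $Z(0)\ne0$. The flow carries this curve to the spiral
$$\tau\mapsto e^{(-1/4+i\varkappa)\tau}Z(x_0e^{-\tau})$$
in the section $x=x_0$.

Carry the spiral on to the section $v=0$ of the homothetic orbit, with coordinates $(\psi-\pi/4,w)$. We obtain a curve $\Gamma(\tau)\to0$ with
$$d\Gamma/d\tau=\mathsf B\Gamma+o(|\Gamma|),$$
where $\mathsf B$ is a real matrix with eigenvalues $-\frac14\pm i\varkappa$. The curve crosses both axes infinitely often.

The off-diagonal entries of $\mathsf B$ are nonzero, since its eigenvalues are not real. Some diagonal entry is nonzero, since its trace is $-\frac12$. So on at least one axis, all sufficiently late crossings are neither tangent nor perpendicular. At those points $\Gamma$ is transverse to its mirror image in that axis.

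The two reflections are induced by the reversing symmetries $(v,w)\mapsto(-v,-w)$ and $(\psi,v)\mapsto(\pi/2-\psi,-v)$. These map $W^u(\gamma_0^+)$ to $W^s(\gamma_0^+)$ and $W^s(\gamma_0^-)$ respectively.

We have found an orbit $\mathcal O\subset W^u(\gamma_0^+)\cap W^s(\gamma_0^\pm)$, for one of the two signs, along which the intersection is transverse within the isosceles problem. For a late crossing, its first half stays in $0<\psi<\pi/2$, and by symmetry so does its second half. Hence $q=-r^2\sin2\psi<0$ along $\mathcal O$.

### Step 3. Transversality in the planar problem

Complex conjugation splits the variations along $\mathcal O$ into even (isosceles) and odd ones. Each of the two invariant manifolds has a one-dimensional space of odd tangent vectors. We must show that these two lines differ.

Write $\xi=Ae^{i\theta_1}$ and $\eta=-Be^{i\theta_2}$. Put $\theta=\theta_1-\theta_2$ and $p=A^2\dot\theta_1=-B^2\dot\theta_2$. Odd variations satisfy
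$$\dot\theta=(A^{-2}+B^{-2})\,p,\qquad\dot p=U_{\theta\theta}\,\theta .$$
Differentiating $rU=\sum_k(1+s\cos(\theta+2\pi k/3))^{-1/2}$ twice at $\theta=0$ gives
$$rU_{\theta\theta}=\frac s2\Big[(1+s)^{-3/2}-(1-\tfrac s2)^{-3/2}+\tfrac94s\,(1-\tfrac s2)^{-5/2}\Big].$$
This is positive for $0<s\le1$, by strict convexity of $t\mapsto t^{-3/2}$. So $\theta p$ is strictly increasing along every nonzero odd variation.

In the variables of Step 1,
$$\theta p=\rho^{1/2}\operatorname{Im}\delta\beta\,\big(\operatorname{Im}\delta Y-(Y/\beta)\operatorname{Im}\delta\beta\big).$$
The ratio $Y/\beta$ stays bounded at ejection, because the unstable direction of the saddle is not $\beta=0$. So $\theta p\to0$ at ejection for a variation tangent to $W^u$. In the same way, $\theta p\to0$ at collision for a variation tangent to $W^s$. No nonzero variation can do both. Hence the intersection is transverse.

### Step 4. The engine

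By Step 1, the transverse connection persists for small $c>0$. Along it, $w_c=\int_{-\infty}^\infty q\,dt$ converges. The tails are uniformly small, since $|q|\le C|X|$, $X$ decays exponentially in $\sigma$, and $dt\le C\,d\sigma$. Therefore $|w_c|\to|\int_{\mathcal O}q\,dt|>0$. Fix a small $c>0$ with $w_c\ne0$.

Let $\Sigma$ be a small piece of $\{\dot I=0\}$ transverse to $\gamma_c^+$ and invariant under $\eta\mapsto\zeta\eta$. Let $\varphi=\arg\xi$. Let $P$ be the return map, where an arrival at the corresponding section of $\gamma_c^-$ is followed by the exchange $\xi\leftrightarrow\eta$.

The symmetry gives three transverse homoclinic orbits $(x_i^a)_{i\in\mathbb Z}$, $a=0,1,2$, of the hyperbolic fixed point of $P$. Together with that point they form a hyperbolic set.

For large $m$, concatenate the segments $(x_i^a)_{-m\le i<m}$ according to $\omega\in\{0,1,2\}^{\mathbb Z}$. The jumps are $O(\vartheta^m)$ for some $\vartheta<1$. The shadowing lemma gives orbits $x^\omega$ of $f=P^{2m}$, within $O(\vartheta^m)$ of the concatenations and satisfying (E1).

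If two sequences agree for $i<0$, their orbits differ by $O(\vartheta^m)$ at time zero and converge exponentially in the past, with constants independent of $m$. This gives (E2) for large $m$.

Let $I_0$ be the mean of $I$ over a segment, which is the same for the three segments. As $m\to\infty$,
$$\mathbf i(x_0^\omega)=o(1),\qquad\mathbf q(x_0^\omega)=e^{i\phi_m}\zeta^{\omega_0}w_c+o(1),$$
with a phase $\phi_m$ independent of $\omega$. Every direction is within $\pi/3$ of one of these three directions, and $\cos(\pi/3)>1/3$. So (E3) holds. ∎

## 6. An engine when $m_1\ne m_2$

Regard bodies 1 and 2 as a binary. Write $Q_3=re^{i\alpha}$, $u=1/r$ and $M=M_3$. Let $(L,\ell,z)$ be the Poincaré variables of the binary, with angles measured from the direction $\alpha$. Thus $L$ is the Kepler action, $\ell$ is the mean longitude, and $z\in\mathbb R^2$ describes the eccentricity and the pericentre.

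On a reduced level of negative energy, *parabolic infinity* $\{u=\dot r=0\}$ is a union of periodic orbits labelled by $z$. Its stable and unstable manifolds consist of the orbits on which body 3 escapes or arrives parabolically. A scattering map sends the past label $z^-$ of a homoclinic orbit to its future label $z^+$.

**Theorem A** ([GMPS]; for this formulation see conditions (A0)–(A1) of [GP] and their verification there). *Let $m_1\ne m_2$ and $h<0$, and let $c$ be large.*

*The stable and unstable manifolds of parabolic infinity intersect transversally along two homoclinic channels. Along them the binary stays nearly circular, and body 3 makes one passage close to a Kepler parabola whose size tends to infinity with $c$.*

*The two scattering maps $S_0,S_1$ are local area-preserving diffeomorphisms. In suitable coordinates $(\vartheta,J)$ around an invariant circle of $S_0$,*
$$S_0(\vartheta,J)=\big(\vartheta+\beta+\tau J+O(J^2),\ J+O(J^3)\big),\qquad\tau\ne0,$$
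*and the image of $\{J=0\}$ under $S_1$ crosses $\{J=0\}$ transversally at some point.*

We shall build a horseshoe in which any one excursion can be made much longer than its neighbours.

### Step 1. A hyperbolic chain

This is the transversality–torsion argument used in [GMPS]. Near the preimage of the crossing point, use $(J,J\circ S_1)=(j/n,j_1/n)$ as coordinates. For bounded $j,j_1$ and $n\to\infty$, the fixed-point equations of $S_0^nS_1$ are
$$j=j_1+o(1),\qquad \tau j_1=\beta_n+o(1)\pmod{2\pi},$$
for some constants $\beta_n\in[0,2\pi)$. Brouwer's theorem gives a bounded solution. There the trace of the derivative is $n\tau\,\partial_\vartheta(J\circ S_1)+o(n)$, and the determinant is $1$. So the fixed point is hyperbolic for large $n$.

We obtain a periodic sequence $(\mathcal O_j)_{j\in\mathbb Z}$ of channel orbits. Each ends at the label where the next begins, and the composition of their scattering maps over a period is hyperbolic. Let $\Sigma_j$ be small cross-sections to $\mathcal O_j$, chosen periodically.

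### Step 2. The direction of escape turns

*For large $c$, the angle $\alpha$ increases along each $\mathcal O_j$ by an amount in $(2\pi,2\pi+\pi/4)$.*

Let $G=\operatorname{Im}(\bar Q_3v_3)$, which is of order $c$, and let $A=-iGv_3/M-e^{i\alpha}$. At both ends of the orbit $A=-e^{i\alpha}$. So it suffices to compute the rotation of $A$. Normalize $A=1$ and $\alpha=-\pi$ at $t=-\infty$.

The perturbing acceleration is $\nabla(u^3\mathcal P(\alpha,t))+O(u^5)$, where $\mathcal P$ is a positive multiple of $I_2+3\operatorname{Re}(q_2e^{-2i\alpha})$. Direct differentiation gives
$$M\frac{dA}{d\alpha}=e^{i\alpha}\Big(2u^2\mathcal P_\alpha+i\big(3u^2\mathcal P+u\frac{du}{d\alpha}\mathcal P_\alpha\big)\Big)+O(G^{-6}),$$
where $\mathcal P_\alpha$ is the partial derivative.

As $c\to\infty$, we have $G^2u/M\to1+\cos\alpha$ in $C^1$. The elements of the binary change by $O(\int u^3dt)=O(G^{-3})$, while the number of its revolutions per unit of $\alpha$ tends to infinity. So, with an error $o(G^{-4})$ in the integral, we may replace $\mathcal P$ by its time average $a_0+a_1\cos2\alpha+a_2\sin2\alpha$. Here $a_0$ is positive and bounded away from zero.

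Integrate the imaginary part over $[-\pi,\pi]$, leaving out the common factor $M^2G^{-4}$. The $a_0$ term gives $6\pi a_0$. The $a_1$ term gives $(-4\pi+3\pi+\pi)a_1=0$. The $a_2$ term is odd. Hence $A$ turns by $6\pi Ma_0G^{-4}(1+o(1))$, which proves the claim. Fix such a $c$.

### Step 3. Half of a long excursion

**Lemma 7.** *On each sufficiently small $\Sigma_j$ there are $C^1$ functions $u^+,z^+,\alpha^+$, with $du^+\neq0$, such that:*

- *The stable manifold is $\{u^+=0\}$. On it, $z^+$ and $\alpha^+$ are the limits of $z$ and of the increment of $\alpha$.*
- *Where $u^+>0$, the orbit reaches an apocentre, and $u^+,z^+,\alpha^+$ are the values there, in suitable coordinates near infinity.*
- *The real lift $\ell^+$ of the phase at that apocentre satisfies, uniformly as $u^+\to0^+$,*
$$\ell^+=k\,(u^+)^{-3/2}(1+o(1)),\qquad d\ell^+=-\tfrac32k\,(u^+)^{-5/2}\big(du^++o(1)\big),\tag{13}$$
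*where $k>0$ depends only on $h$ and the masses.*

*The same holds backwards in time, with $u^-,z^-,\alpha^-$ and $-\ell^-$.*

*Proof.* Let $y$ be the radial velocity. The Hamiltonian is
$$H_0(L)+\mu_3\big(\tfrac12y^2-Mu\big)+u^2H_2(L,z)+O(u^3),\qquad H_0'>0,$$
and it is analytic in $u$ at $0$. The Poisson bracket of a term of order $u^i$ with any part of this Hamiltonian other than $H_0$ has order $u^{i+1}$. So four averaging steps, with generating functions of orders $u^3,\dots,u^6$, move all dependence on $\ell$ to order $u^7$.

In the new coordinates, redefine $y$ to be exactly $\dot r$. Then $\dot u=-u^2y$ and $\dot y=-u^2(M+O(u))$, while $\dot L,\dot z,\dot\alpha$ are $O(u^2)$. Take $y$ as the independent variable and put $\xi=(u,L,z,\alpha)$. We get
$$\frac{d\xi}{dy}=V_0(\xi,y)+u^5V_1(\xi,y,\ell),\qquad\frac{d\ell}{dy}=-\frac{\Omega_0(\xi,y)+u^5\Omega_1(\xi,y,\ell)}{u^2}.$$
All four functions are smooth, $\Omega_0=H_0'(L)/M+O(u)$, and $du/dy=y/(M+O(u))$.

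Flow from $\Sigma_j$ to a section $y=y_0$, with $y_0>0$ small, and then integrate down to $y=0$. Along the way $u$ decreases. If $u$ reaches $0$, continue the equation for $\xi$ with the term $u^5V_1$ deleted. Define $u^+,z^+,\alpha^+$ as the values at $y=0$. Then $u^+<0$, $u^+=0$ and $u^+>0$ correspond to hyperbolic escape, parabolic escape and return.

Consider a variation of unit size at $y_0$. Since $u$ is decreasing, the variational equation for $\ell$ gives
$$|\delta\ell|\le Cu^{-3}\big(1+\sup|\delta\xi|\big),$$
with the supremum over the interval already traversed. So the term $u^5V_1$ contributes only $O(u^2)(1+\sup|\delta\xi|)$ to the variational equation for $\xi$. By Gronwall's inequality, $\delta\xi$ and $d\,\delta\xi/dy$ are uniformly bounded.

The same bounds hold if $u^5V_1$ is smoothly cut off between $u=\epsilon$ and $u=2\epsilon$. The cutoff changes the variational equation by $O(\epsilon^2)$. So the resulting smooth maps converge in $C^1$ as $\epsilon\to0$, and $u^+,z^+,\alpha^+$ are $C^1$. A bounded variation within the energy level with $\delta u(y_0)=1$ has $\delta u^+=1+O(y_0)\ne0$.

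Finally, suppose $u^+>0$. Then
$$u(y)=u^++\frac{y^2}{2M}(1+O(u)),\qquad \delta u(y)=\delta u^++O(y).$$
Substitute $y=\sqrt{u^+}\,t$ in
$$\ell^+=\ell(y_0)+\int_0^{y_0}u^{-2}(\Omega_0+u^5\Omega_1)\,dy,\qquad \delta\ell^+=-2\int_0^{y_0}\Omega_0u^{-3}\delta u\,dy+O\big((u^+)^{-3/2}\big).$$
Dominated convergence gives (13). ∎

### Step 4. Gluing

By the transversality in Theorem A, $(u^-,u^+,z^-)$ are coordinates on $\Sigma_j$. Given a sequence $(u_j,z_j)$, let $p_j\in\Sigma_j$ have coordinates $(u_j,u_{j+1},z_j)$. Define
$$s_j=\Big(\frac{\ell^+(p_{j-1})-\ell^-(p_j)}{2k}\Big)^{-2/3}\ \text{ if }u_j>0,\qquad s_j=u_j\ \text{ if }u_j\le0 .$$
By (13), $s_j$ is $C^1$, has the sign of $u_j$, and satisfies $ds_j=du_j$ where $u_j=0$.

For positive integers $n_j$, consider the equations
$$s_j=(\pi n_j/k)^{-2/3},\qquad z_{j+1}-z^+(p_j)=0\qquad(j\in\mathbb Z).\tag{14}$$
They say that the forward orbit of $p_{j-1}$ and the backward orbit of $p_j$ reach an apocentre with the same $u$, $z$ and $\ell\bmod2\pi$. The energy then determines $L$. So a solution of (14) is an orbit of the reduced flow.

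The left sides define a $C^1$ map on $\ell^\infty$ that vanishes at the chain $(\mathcal O_j)$. Its derivative there is triangular. One diagonal block is the identity. The other is $\delta z\mapsto(\delta z_{j+1}-DS\,\delta z_j)_j$, where $S$ is the scattering map of $\mathcal O_j$; it is invertible by Step 1.

The inverse function theorem now solves (14) for all sequences with $n_j\ge n_*$, if $n_*$ is large. The solution is $O(n_*^{-2/3})$-close to the chain. We need two further properties.

*Locality.* Each equation involves only neighbouring indices. So operators close to the derivative above remain invertible in slowly varying exponential weights. By the mean value theorem, if two sequences $(n_j)$ agree within distance $l$ of an index $i$, then
$$|\Delta p_i|\le Cn_*^{-2/3}\theta^{\,l},\tag{15}$$
with $C$ and $\theta<1$ independent of the sequences.

*Hyperbolicity.* The linearized conditions for matching $(u,z,\ell)$ at the apocentres are uniquely solvable in $\ell^\infty$ for any bounded inhomogeneous term, provided the $n_j$ are bounded. Indeed, eliminate the $u$-condition and use the invertibility of the linearization of (14). For bounded $n_j$, the flow maps between the sections $\Sigma_j$ and the apocentre section have bounded derivatives and inverses. So the operator in (E1) is boundedly invertible for the maps $p_j\mapsto p_{j+1}$, and hence for their compositions of any fixed length.

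### Step 5. The engine

Put $\Sigma=\Sigma_0$ and $\varphi=\alpha$. Lift the chain so that it starts from $\Sigma_0$ with $\alpha=0$ and its directions match at infinity. Let $\alpha_j$ be the direction at infinity between $\mathcal O_{j-1}$ and $\mathcal O_j$.

By Step 2, the numbers $e^{2i\alpha_j}$ advance by a periodic sequence of angles in $(0,\pi/2)$. Choose a multiple $P$ of the period such that every unit $\lambda$ is within an angle $\pi/4$ of some $e^{2i\alpha_a}$ with $1\le a\le P$.

Let $f$ be the map $p_0\mapsto p_P$, and let $\mathcal A=\{1,\dots,P\}$. The symbol $a$ prescribes $n_j=n^*$ for the $a$-th excursion of a block and $n_j=n_*$ for the others, where $n^*>n_*$. Step 4 gives continuous dependence on $\omega$, and (E1).

The rotation $g$ is a sum of the $C^1$ functions $\pm\alpha^\pm(p_j)$. So (15) gives (E2) for large $n_*$, uniformly in $n^*$. Fix $n_*$ so large that, in addition, the direction $\tilde\alpha_a$ of the $a$-th apocentre is always within $1/100$ of $\alpha_a$.

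Now let $n^*\to\infty$. The long excursion has $u_a=(\pi n^*/k)^{-2/3}(1+o(1))$, and the rest of the block stays bounded. Use $|dt|=|dy|/(u^2(M+O(u)))$ and the formula for $u(y)$ from Lemma 7. Uniformly in $\omega$, a block with symbol $a$ satisfies
$$\int dt\sim k_1n^*,\qquad\int I_3\,dt\sim k_2(n^*)^{7/3},\qquad\int q_3\,dt\sim k_2(n^*)^{7/3}e^{2i\tilde\alpha_a},$$
with $k_1,k_2>0$ independent of $a$.

Take $I_0=(k_2/k_1)(n^*)^{4/3}$. Then $\mathbf i=o(|\mathbf q|)$. Since $\cos(\pi/4+1/50)>1/3$, (E3) holds for large $n^*$.

This proves Proposition 3 and completes the proof of Theorem 1. ∎
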